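\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\cut}{cut}

\begin{document}

\title{Isoperimetry and concentration for infinite\\
percolation clusters on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the fluctuations of the set of vertices that lie in infinite clusters
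of Bernoulli bond percolation, on an arbitrary infinite transitive graph and at
an arbitrary parameter $p\in(p_c,1)$.

Our main result is a concentration inequality for all local observables of this
set. With probability $1-Ce^{-x}$, the deviation from the mean is bounded by
two terms: the Gaussian term of the bounded differences inequality, and the
largest total oscillation that $O(x)$ edges can separate from infinity. The
proof combines Marton's coupling with the supercritical sharpness theorem of
Diskin, Easo, Radhakrishnan, Sudakov and Tassion. It uses no renormalization.

We deduce that the number of vertices of an $n$-point set that lie in infinite
clusters deviates from its mean by $t$ with probability at most
$C\exp(-c\min\{t^2/n,\Phi(t)\})$, where $\Phi$ is the isoperimetric function,
and we prove matching lower bounds. This extends the surface-order large
deviation estimates known on $\Z^d$ to all transitive graphs and all scales of
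deviation. We also characterize the vertex sets on which the infinite clusters
satisfy Gaussian concentration. For the whole graph, this happens if and only if
the graph is nonamenable.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

In supercritical percolation on a transitive graph, every vertex belongs to an
infinite cluster with the same probability $\theta>0$. The number $N_\Lambda$ of
such vertices in a finite set $\Lambda$ therefore has mean $\theta|\Lambda|$.
Its fluctuations differ from those of a sum of independent variables, because
closing the boundary of a region disconnects all of its vertices at once. For a
box of $\Z^d$, the probability of a macroscopic excess is exponentially small in
the volume, whereas that of a macroscopic deficit is exponentially small only in
the surface area. These results go back to Durrett and Schonmann \cite{DS} in
the plane; see Pisztora \cite{Pis} and Cerf \cite{Cerf} for higher dimensions.
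The estimates for a deficit rest on planar duality or on coarse graining.

What is the cost of a deficit on a general transitive graph, where neither tool
is available? To our knowledge this has remained open, even for deviations
proportional to $|\Lambda|$. We answer it here up to constants, for every finite
set $\Lambda$ and throughout the supercritical phase.

The corresponding question for a single cluster is now understood. The
probability that the cluster of a vertex is finite and has at least $n$ vertices
decays exponentially in the isoperimetric function $\Phi(n)$. This was proved by
Kesten and Zhang \cite{KZ} for $\Z^d$, by Hermon and Hutchcroft \cite{HH} for
nonamenable graphs, by Contreras, Martineau and Tassion \cite{CMT} for graphs of
polynomial growth, and recently by Diskin, Easo, Radhakrishnan, Sudakov and
Tassion \cite{DERST} for all transitive graphs; see also \cite{DLRSV} for the
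isoperimetry of the infinite clusters. The theorem of \cite{DERST} also bounds
the probability that a \emph{prescribed} set is disconnected from infinity. A
deficit in $N_\Lambda$ does not prescribe the disconnected set. The number of
candidates is exponential in the volume, while the bound for each may be only of
surface order. Moreover, the deficit has to be detected against a background of
about $(1-\theta)|\Lambda|$ vertices that are disconnected in any case.

General concentration theorems do not apply either. A single edge can disconnect
arbitrarily many vertices, which rules out the bounded differences inequality.
Chazottes, Gallo and Takahashi \cite{CGT} prove Gaussian concentration for
fields whose values are determined by finite random windows of an i.i.d.\ field,
but no finite set of edges certifies that a cluster is infinite. Ray and Spinka
\cite{RS} show that, on nonamenable graphs and for $p$ close to $1$, the
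infinite clusters dominate a product measure and, under a further hypothesis,
are a finitary factor of an i.i.d.\ field. Both properties fail on amenable
graphs.

We obtain three results.

The first, Theorem~\ref{thm:main}, is a concentration inequality for every local
function of the infinite clusters. The usual Gaussian term is corrected by a
single deterministic term, which measures how much of the observable can be cut
off from infinity with a given number of edges.

The second, Theorem~\ref{thm:sharp}, shows that both terms are needed. The cost
of a deficit $t$ in $N_\Lambda$ is, up to constants, the smaller of
$t^2/|\Lambda|$ and the number of edges required to separate of order $t$
vertices of $\Lambda$ from infinity.

The third, Theorem~\ref{thm:GCB}, is a necessary and sufficient condition for
the trace of the infinite clusters on a set of vertices to satisfy Gaussian
concentration. It characterizes amenability at every supercritical parameter.

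The proof compares percolation with an arbitrary law of small relative entropy,
by means of Marton's coupling \cite{Mar}. Finite clusters are sorted into three
classes. For small clusters, the influence of an edge is bounded by the overlap
of random windows, a technique used in \cite{CGT} for finitary codings. Large
clusters that carry much of the observable need few vertices to be specified, so
a union bound over the estimate of \cite{DERST} is affordable. The remaining
clusters can be too numerous for a union bound. For them we use that creating a
large finite cluster in a typical configuration requires changing many edges,
by a counting argument of Pete \cite[Appendix]{CP}, and we charge these changes
to the coupling. (Concentration of the product measure is also combined with
isoperimetry, for a different purpose, in \cite[Section~10]{Cerf26}.) Graphs of
quadratic growth are borderline for this argument and are treated by a covering
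argument instead.

Section~\ref{sec:setting} fixes notation and states the results we quote.
Section~\ref{sec:main} proves the concentration inequality and its sharpness.
Section~\ref{sec:appl} draws consequences for particular graphs and sets, and
Section~\ref{sec:open} lists some remaining questions.

\section{Infinite clusters, cutsets, and Gaussian concentration}
\label{sec:setting}

\subsection{Infinite clusters and cutsets}

Throughout, $G=(V,E)$ is an infinite, connected, locally finite,
vertex-transitive graph of degree $\Delta$, and $p\in(p_c(G),1)$ is fixed. The
letters $c,C$ denote positive constants that depend only on $G$ and $p$ and may
change from one occurrence to the next.

For $S\subset V$, let $\partial S$ be the set of edges with exactly one endpoint
in $S$, and $\overline S$ the set of edges with at least one endpoint in $S$.
The ball of radius $r$ around $v$ is $B(v,r)$. For a function $a$ on $V$ we
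write $a(S)=\sum_{v\in S}a_v$.

Let $\Pp$ be the law of Bernoulli bond percolation $\omega\in\{0,1\}^E$ with
parameter $p$. Clusters are regarded as sets of vertices. We write $K_v$ for the
cluster of $v$, put $K_S=\bigcup_{v\in S}K_v$, and let $\cK=\cK(\omega)$ be the
collection of all finite clusters. The field we study is
\[
Y_v=\1\{|K_v|=\infty\},\qquad v\in V .
\]
We set $\theta=\E Y_v>0$ and $N_\Lambda=\sum_{v\in\Lambda}Y_v$.

\begin{definition}[Cutsets and isoperimetric functions]
For a finite set $W\subset V$, a set $\Lambda\subset V$ and a real $t>0$, let
\begin{align*}
\cut(W)&=\min\{|\partial S|:\ S\text{ finite},\ W\subset S\},\\
\Phi_\Lambda(t)&=\min\{|\partial S|:\ S\text{ finite},\ |S\cap\Lambda|\ge t\},
\end{align*}
with $\min\emptyset=\infty$. The \emph{isoperimetric function} of $G$ is
$\Phi=\Phi_V$. For finitely supported $a:V\to[0,\infty)$ and $y\ge0$, let
\[
M_a(y)=\max\{a(S):\ S\text{ finite},\ |\partial S|\le y\}.
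\]
\end{definition}

Thus $M_a(y)$ is the largest weight that $y$ edges can separate from infinity.
Clearly $\Phi_\Lambda\ge\Phi$. Taking $k$ disjoint images of a finite set under
automorphisms gives
\begin{equation}\label{eq:subadd}
\Phi(kt)\le k\,\Phi(t),\qquad k=1,2,\dots
\end{equation}
The graph is \emph{nonamenable} if $\inf|\partial S|/|S|>0$, the infimum being
over nonempty finite sets.

\subsection{Concentration bounds and relative entropy}

A function $f:\{0,1\}^V\to\R$ is \emph{local} if it depends on finitely many
coordinates. Its oscillation $\delta_vf$ at $v$ is the largest change of $f$
that can be caused by changing the coordinate $v$. We regard $\delta f$ as a
function on $V$, with Euclidean norm $\|\delta f\|_2$.

\begin{definition}[Gaussian concentration]
For $U\subset V$, the field $(Y_v)_{v\in U}$ satisfies \emph{Gaussian
concentration} if there is $A<\infty$ such that
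\[
\log\E\, e^{\lambda(f(Y)-\E f(Y))}\le \tfrac12A\lambda^2\|\delta f\|_2^2
\]
for all $\lambda\in\R$ and all local $f$ that depend only on coordinates in $U$.
\end{definition}

Let $H(\Q)$ denote the relative entropy of a probability measure $\Q$ on
$\{0,1\}^E$ with respect to $\Pp$. We obtain tail bounds through the following
standard observation.

\begin{lemma}\label{lem:tail}
Let $F$ be a bounded measurable function of $\omega$. If $\E_\Q F\le t$ for
every $\Q$ with $H(\Q)\le x$, then $\Pp(F>t)\le e^{-x}$.
\end{lemma}

\begin{proof}
Otherwise $\Q=\Pp(\,\cdot\mid F>t)$ has $H(\Q)=-\log\Pp(F>t)<x$ and $\E_\Q F>t$.
\end{proof}

\subsection{Supercritical sharpness and volume growth}

We rely on two external results.

\begin{theorem}[{\cite[Theorems 1 and 2]{DERST}}]\label{thm:DERST}
There is $c_0=c_0(G,p)\in(0,1]$ such that, for every vertex $v$, every finite
$S\subset V$ and every $n\ge1$ (an integer in \eqref{eq:rad}),
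\begin{align}
\Pp\big(|K_S|<\infty,\ \cut(K_S)\ge n\big)&\le e^{-c_0n},\label{eq:cut}\\
\Pp\big(n\le|K_v|<\infty\big)&\le e^{-c_0\Phi(n)},\label{eq:vol}\\
\Pp\big(|K_v|<\infty,\ K_v\not\subset B(v,n)\big)&\le e^{-c_0n}.\label{eq:rad}
\end{align}
\end{theorem}

\begin{theorem}[Growth and isoperimetry \cite{Gro,Tro,CSC,LMS}]\label{thm:geom}
Either $|B(v,r)|\ge cr^3$ for all $r\ge1$, or $cr^d\le|B(v,r)|\le Cr^d$ for all
$r\ge1$, with $d\in\{1,2\}$. Moreover, for each $d\ge1$, a lower bound of order
$r^d$ on $|B(v,r)|$ implies a lower bound of order $n^{(d-1)/d}$ on $\Phi(n)$.
\end{theorem}

This form of the statement is recalled in \cite[Section~1]{Hut}. A graph of
linear growth has infinitely many disjoint cutsets of bounded size around a
vertex, and hence $p_c=1$. Since $p_c<p<1$, at least one of the following holds:
\begin{itemize}
\item[(A)] $\Phi(n)\ge cn^{2/3}$ for all $n\ge1$;
\item[(B)] $|B(v,r)|\le Cr^2$ for all $r\ge1$, and $\Phi(n)\ge cn^{1/2}$ for all
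$n\ge1$.
\end{itemize}
In both cases \eqref{eq:vol} gives
\begin{equation}\label{eq:sqrt}
\Pp(n\le|K_v|<\infty)\le e^{-c\sqrt n}\quad(n\ge1),
\qquad
\chi:=\E\big[|K_v|^2;\,|K_v|<\infty\big]<\infty .
\end{equation}

\section{Concentration for the infinite clusters}\label{sec:main}

This section contains the general inequality, a purely Gaussian bound for upper
deviations of increasing observables, and the lower bounds that show these
estimates to be of the right order.

\subsection{Cutsets account for all non-Gaussian deviations}

\begin{theorem}\label{thm:main}
There is $C=C(G,p)<\infty$ such that, for every local $f:\{0,1\}^V\to\R$ and
every $x\ge1$,
\[
\Pp\Big(|f(Y)-\E f(Y)|>C\big(\sqrt x\,\|\delta f\|_2+M_{\delta f}(Cx)\big)\Big)
\le Ce^{-x}.
\]
\end{theorem}

\begin{remark}
For independent variables, the bounded differences inequality gives the first
term alone. The second term describes the obvious way to do worse: the closing
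of $x$ prescribed edges has probability $(1-p)^x$, and can force $Y$ to vanish
on a set of weight $M_{\delta f}(x)$.
\end{remark}

The basic tool is Marton's coupling \cite{Mar}; see also \cite[Chapter~8]{BLM}.
We need both of its estimates for one and the same coupling, on an infinite
product, so we include the short proof for Bernoulli variables. Put
$p_*=\min\{p,1-p\}$.

\begin{theorem}[Marton's coupling]\label{thm:Marton}
If $H(\Q)<\infty$, there is a coupling $\mathbf P$ of $\omega\sim\Pp$ and
$\omega'\sim\Q$ for which both
\[
\sum_{e\in E}\mathbf E\big[\mathbf P(\omega_e\ne\omega'_e\mid\omega)^2\big]
\quad\text{and}\quad
\sum_{e\in E}\mathbf E\big[\mathbf P(\omega_e\ne\omega'_e\mid\omega')^2\big]
\]
are at most $H(\Q)/(2p_*^2)$.
\end{theorem}

\begin{proof}
Number the edges $1,2,\dots$, and let $U_1,U_2,\dots$ be independent and uniform
on $[0,1]$. Set $\omega_i=\1\{U_i\le p\}$ and $\omega'_i=\1\{U_i\le q_i\}$, where
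$q_i$ is the $\Q$-probability that edge $i$ is open given that the earlier edges
are in the states $\omega'_1,\dots,\omega'_{i-1}$. The chain rule and Pinsker's
inequality give $2\sum_i\mathbf E(q_i-p)^2\le H(\Q)$.

Given $\omega'$, the variable $U_i$ is uniform on $[0,q_i]$ or on $(q_i,1]$,
according to $\omega'_i$. The conditional probability that
$\omega_i\ne\omega'_i$ is then $(q_i-p)_+/q_i$ or $(p-q_i)_+/(1-q_i)$. Given
$\omega$ and $U_1,\dots,U_{i-1}$, the variable $U_i$ is uniform on $[0,p]$ or on
$(p,1]$, and the conditional probability is $(p-q_i)_+/p$ or $(q_i-p)_+/(1-p)$.
All four quantities are at most $|q_i-p|/p_*$. This proves the second bound, and
the first follows from Jensen's inequality.
\end{proof}

From now on $(\omega,\omega')$ always denotes this coupling. For a finite
$K\subset V$, let
\[
D(K)=\#\{e\in\overline K:\ \omega_e\ne\omega'_e\}.
\]
If $K$ is a cluster of one of the two configurations and $D(K)=0$, then $K$ is
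also a cluster of the other. The next lemma is the version for clusters of the
overlap estimate in \cite[Section~3.1]{CGT}. We need it on both sides of the
coupling.

\begin{lemma}\label{lem:cluster}
Let $g$ be a nonnegative function of finite subsets of $V$, and let
$\kappa=\Delta/p_*^2$. Then
\begin{align}
\mathbf E\sum_{K\in\cK(\omega)}g(K)D(K)
&\le\Big(\kappa H(\Q)\ \E\sum_{K\in\cK}|K|\,g(K)^2\Big)^{1/2},\label{eq:Pside}\\
\mathbf E\sum_{K\in\cK(\omega')}g(K)D(K)
&\le\Big(\kappa H(\Q)\ \E_\Q\sum_{K\in\cK}|K|\,g(K)^2\Big)^{1/2}.\label{eq:Qside}
\end{align}
\end{lemma}

\begin{proof}
Let $g_e(\omega)$ be the sum of $g(K)$ over those $K\in\cK(\omega)$ with
$e\in\overline K$. There are at most two such clusters, and
$|\overline K|\le\Delta|K|$, so
$\sum_eg_e^2\le2\Delta\sum_{K\in\cK}|K|g(K)^2$. The left side of
\eqref{eq:Pside} equals
$\sum_e\mathbf E[g_e(\omega)\,\mathbf P(\omega_e\ne\omega'_e\mid\omega)]$. Apply
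the Cauchy--Schwarz inequality and Theorem~\ref{thm:Marton}. The proof of
\eqref{eq:Qside} is the same.
\end{proof}

The right side of \eqref{eq:Qside} involves the unknown law $\Q$. We will bound
it by the quantity being estimated, and then use that, for $y,\eta,b\in[0,\infty)$,
\begin{equation}\label{eq:self}
y\le\eta+\sqrt{by}\quad\Longrightarrow\quad y\le2\eta+b .
\end{equation}

We now fix $x\ge1$ and a nonconstant local $f$. Theorem~\ref{thm:main} is
invariant under multiplication of $f$ by a positive number, so we normalize
\[
\|\delta f\|_2^2=x .
\]
The Gaussian term $\sqrt x\,\|\delta f\|_2$ then equals $x$. We replace $Y$ by a
local field, truncating each cluster at a size that depends on the oscillation
of $f$ at the vertex.

\begin{definition}[Truncation]\label{def:trunc}
Let $J=\{v:0<\delta_vf\le1\}$. Put $a_v=\delta_vf$ for $v\in J$, and $a_v=0$
otherwise. For $v\in J$, let
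\[
\ell_v=1+\log(1/a_v^2)\ge1,\qquad R_v=\ell_v^8 .
\]
Set $Z_v=0$ if $v\in J$ and $|K_v|<R_v$, and $Z_v=1$ otherwise. A vertex is
\emph{trapped} if it belongs to $J$ and $R_v\le|K_v|<\infty$. Let $T$ be the sum
of $a_v$ over the trapped vertices.
\end{definition}

We will often use the two bounds
\begin{equation}\label{eq:ell}
\sum_{v\in J}e^{-\ell_v}\le\sum_{v\in J}a_v^2\le x,
\qquad
e^{-b\ell_v^4}\le C_b\,e^{-3\ell_v}\quad(b>0),
\end{equation}
where $C_b$ depends only on $b$. The oscillations that exceed $1$ have sum at
most $\|\delta f\|_2^2=x$. For $v\in J$, we have $Y_v\ne Z_v$ exactly when $v$
is trapped. Together with \eqref{eq:sqrt} and \eqref{eq:ell}, this gives
\begin{equation}\label{eq:YZ}
|f(Y)-f(Z)|\le x+T,
\qquad
\E T\le\sum_{v\in J}e^{-c\ell_v^4}\le Cx .
\end{equation}
It remains to control $f(Z)$ and the upper tail of $T$.

\paragraph{Small clusters.}

\begin{proposition}\label{prop:small}
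We have $\Pp(|f(Z)-\E f(Z)|>Cx)\le2e^{-x}$.
\end{proposition}

\begin{proof}
Let $H(\Q)\le x$. For finite $K\subset V$, define
\[
\alpha(K)=\sum_{v\in K\cap J:\ |K|<R_v}a_v,
\qquad
\beta(K)=|K|^2\sum_{v\in K\cap J:\ |K|<R_v}a_v^2,
\qquad
W=\sum_{K\in\cK}\beta(K).
\]
The variable $W$ is bounded, and $\E W\le\chi\sum_va_v^2\le\chi x$.

We first bound $W$ under $\Q$. A finite cluster of $\omega'$ with $D(K)=0$ is a
cluster of $\omega$, so
\[
W(\omega')\le W(\omega)+\sum_{K\in\cK(\omega')}\beta(K)D(K).
\]
The choice of $R_v$ ensures that, for every $K$,
\[
|K|\,\beta(K)\le\max_{v\in J}R_v^4a_v^2\le\sup_{\ell\ge1}\ell^{32}e^{1-\ell}<\infty .
\]
Hence $\sum_{K\in\cK}|K|\beta(K)^2\le CW$, and \eqref{eq:Qside} gives
$\E_\Q W\le\chi x+(Cx\,\E_\Q W)^{1/2}$. By \eqref{eq:self}, $\E_\Q W\le Cx$.

Suppose now that $Z_v(\omega)\ne Z_v(\omega')$. Then $v\in J$, and in one of the
two configurations the cluster $K$ of $v$ has $|K|<R_v$ and is not a cluster of
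the other. Thus $D(K)\ge1$, and
\[
|f(Z(\omega))-f(Z(\omega'))|
\le\sum_{K\in\cK(\omega)}\alpha(K)D(K)+\sum_{K\in\cK(\omega')}\alpha(K)D(K).
\]
By the Cauchy--Schwarz inequality, $|K|\alpha(K)^2\le\beta(K)$. So
Lemma~\ref{lem:cluster} yields
\[
|\E_\Q f(Z)-\E f(Z)|\le(\kappa x\,\E W)^{1/2}+(\kappa x\,\E_\Q W)^{1/2}\le Cx .
\]
Apply Lemma~\ref{lem:tail} to $f(Z)$ and to $-f(Z)$.
\end{proof}

\paragraph{Large clusters in dimension at least three.}
For $s\ge1$, say that $v$ is \emph{$s$-fragile} in $\omega$ if one can change at
most $s^{5/8}$ edges of $\omega$ so that the cluster of $v$ has size in
$[s,2s)$. The exponent $5/8$ is chosen between $1/2$ and $2/3$. The following
lemma is a variant of Pete's counting argument; see \cite[Appendix]{CP} and
\cite[Section~3]{Hut}.

\begin{lemma}\label{lem:fragile}
Under \textup{(A)}, $\Pp(v\text{ is $s$-fragile})\le C\exp(-cs^{2/3})$.
\end{lemma}

\begin{proof}
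For a finite $F\subset E$, let $\omega^F$ be $\omega$ with the edges of $F$
flipped. Its law has density at most $p_*^{-|F|}$ with respect to $\Pp$. Let
$\mathcal A_F$ be the event that $s\le|K_v|<2s$ and $F\subset\overline{K_v}$.
Changes to edges that do not touch the resulting cluster can be undone without
affecting that cluster. So if $v$ is $s$-fragile, then
$\omega^F\in\mathcal A_F$ for some $F$ with $|F|\le k:=\lfloor s^{5/8}\rfloor$.
A set of at most $2\Delta s$ edges has at most $(2\Delta s+1)^k$ subsets of size
at most $k$. Therefore
\[
\Pp(v\text{ is $s$-fragile})\le p_*^{-k}\sum_{|F|\le k}\Pp(\mathcal A_F)
\le\Big(\frac{2\Delta s+1}{p_*}\Big)^{k}\,\Pp(s\le|K_v|<2s).
\]
The last probability is at most $\exp(-cs^{2/3})$ by \eqref{eq:vol} and (A), and
$k\log s=o(s^{2/3})$.
\end{proof}

\begin{proposition}\label{prop:A}
Under \textup{(A)}, $\Pp\big(T>Cx+CM_a(Cx)\big)\le Ce^{-x}$.
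\end{proposition}

\begin{proof}
Let $m=M_a(4x/c_0)$. For finite $K\subset V$, put
\[
\gamma(K)=\sum_{v\in K\cap J:\ R_v\le|K|}a_v,
\qquad\text{so that}\qquad
T=\sum_{K\in\cK}\gamma(K).
\]
Call $K$ \emph{heavy} if $\gamma(K)>(m/x)|K|^{1/8}$, and \emph{light} otherwise.
This is a property of the set $K$, and does not involve the configuration.

\smallskip
\noindent\emph{Step 1: heavy clusters.} Consider the following two events.
\begin{itemize}
\item[(i)] Every $S\subset J$ with $\ell(S)\le2x$ and $|K_S|<\infty$ has
$\cut(K_S)\le4x/c_0$.
\item[(ii)] No vertex $v\in J$ with $\ell_v>x$ is trapped.
\end{itemize}
By \eqref{eq:ell}, the number of sets $S\subset J$ with $\ell(S)\le2x$ is at
most
\[
e^{2x}\sum_{S\subset J}e^{-\ell(S)}=e^{2x}\prod_{v\in J}(1+e^{-\ell_v})\le e^{3x}.
\]
So \eqref{eq:cut} shows that (i) fails with probability at most
$e^{3x}e^{-4x}=e^{-x}$. By \eqref{eq:sqrt} and \eqref{eq:ell}, (ii) fails with
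probability at most
\[
C\sum_{v\in J:\ \ell_v>x}e^{-3\ell_v}\le Cxe^{-2x}\le Ce^{-x}.
\]

Assume that (i) and (ii) hold. Each heavy finite cluster $K$ has $\gamma(K)>0$,
so it contains a trapped vertex. Choose one and call it the root of $K$. The
root $v$ satisfies $\ell_v\le x$ by (ii), and $\ell_v\le|K|^{1/8}$ because
$R_v\le|K|$. Let $S_*$ be the set of roots, and for $S\subset S_*$ let
$\Gamma(S)=\sum_{v\in S}\gamma(K_v)$. Distinct roots lie in distinct clusters.
Hence, by (i) and by the definition of heaviness,
\[
\Gamma(S)\le a(K_S)\le m\quad\text{if }\ell(S)\le2x,
\qquad\qquad
\Gamma(S)>\frac mx\,\ell(S)\quad\text{if }S\ne\emptyset .
\]
If $\ell(S_*)>x$, then adding roots one at a time produces a set $S$ with
$x<\ell(S)\le2x$, for which these two bounds contradict each other. Thus
$\ell(S_*)\le x$, and the heavy clusters contribute $\Gamma(S_*)\le m$ to $T$.

\smallskip
\noindent\emph{Step 2: light clusters.} For $s\in\{1,2,4,\dots\}$, let
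\[
g_s(K)=\gamma(K)\,\1\{K\text{ is light},\ s\le|K|<2s\},
\qquad
T_s=\sum_{K\in\cK}g_s(K).
\]
Let $H(\Q)\le x$, and let $K\in\cK(\omega')$ have size in $[s,2s)$. If
$D(K)\le s^{5/8}$, then every vertex of $K$ is $s$-fragile in $\omega$, since
copying $\omega'$ on $\overline K$ turns $K$ into a cluster. Otherwise
$s^{-5/8}D(K)\ge1$. Consequently
\[
T_s(\omega')\le\sum_{v\in J:\ R_v<2s}a_v\1\{v\text{ is $s$-fragile in }\omega\}
+s^{-5/8}\sum_{K\in\cK(\omega')}g_s(K)D(K).
\]
Let $\eta_s$ be the expectation of the first sum, which does not depend on $\Q$.
The definition of lightness gives
\[
\sum_{K\in\cK}|K|\,g_s(K)^2\le\frac mx\,(2s)^{9/8}\,T_s .
\]
Since $T_s$ is bounded, \eqref{eq:Qside} and \eqref{eq:self} now yield
\[
\E_\Q T_s\le\eta_s+\big(Cm\,s^{-1/8}\,\E_\Q T_s\big)^{1/2},
\qquad\text{and so}\qquad
\E_\Q T_s\le2\eta_s+Cm\,s^{-1/8}.
\]
Summing over dyadic $s$, and using Lemma~\ref{lem:fragile} and \eqref{eq:ell},
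\[
\sum_s\eta_s\le C\sum_{v\in J}\ \sum_{s>R_v/2}e^{-cs^{2/3}}
\le C\sum_{v\in J}e^{-c\ell_v^4}\le Cx .
\]
Hence $\E_\Q\sum_sT_s\le C(x+m)$ whenever $H(\Q)\le x$. By Lemma~\ref{lem:tail},
the light clusters contribute at most $C(x+m)$ to $T$, except with probability
$e^{-x}$. Together with Step~1, this proves the proposition.
\end{proof}

\paragraph{Large clusters in dimension two.}
When $\Phi(s)$ is of order $\sqrt s$, the sum over scales in Step~2 no longer
converges. In this case, however, a ball of radius $r$ can be enclosed with
$O(r)$ edges, so the radius estimate \eqref{eq:rad} is enough.

\begin{proposition}\label{prop:B}
Under \textup{(B)}, $\Pp\big(T>M_a(Cx)\big)\le e^{-x}$.
\end{proposition}

\begin{proof}
For an integer $r\ge1$, let $\mathcal A(v,r)$ be the event that the largest
graph distance from $v$ to a vertex of $K_v$ is exactly $r-1$. It depends only
on the edges with both endpoints in $B(v,r)$, and
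$\Pp(\mathcal A(v,r))\le Ce^{-c_0r}$ by \eqref{eq:rad}. If $v$ is trapped, then
$\mathcal A(v,r)$ occurs for exactly one $r=r(v)$. Since
$R_v\le|B(v,r(v))|\le Cr(v)^2$, we have $r(v)\ge c_1\ell_v^4$ for a constant
$c_1>0$.

Call a finite family of pairs $(v_i,r_i)$ \emph{separated} if $v_i\in J$,
$r_i\ge c_1\ell_{v_i}^4$, and the balls $B(v_i,r_i)$ are disjoint. The events
$\mathcal A(v_i,r_i)$ of a separated family are independent. Summing over all
separated families and using \eqref{eq:ell},
\[
\E\sum\prod_ie^{c_0r_i/2}\,\1_{\mathcal A(v_i,r_i)}
\le\prod_{v\in J}\ \prod_{r\ge c_1\ell_v^4}\big(1+Ce^{-c_0r/2}\big)\le e^{Cx}.
\]
By Markov's inequality, with probability at least $1-e^{-x}$, every separated
family all of whose events occur has $\sum_ir_i\le Cx$. Assume this holds.

Go through the trapped vertices in decreasing order of $r(v)$, and keep $v$ if
$B(v,r(v))$ is disjoint from the balls kept so far. This gives a separated
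family $(v_i,r_i)$ whose events occur, and every trapped vertex lies in some
$B(v_i,2r_i)$. The sets $\partial B(v_i,\rho)$, for integers
$\rho\in[2r_i,3r_i]$, are disjoint and contain at most
$\Delta|B(v_i,3r_i)|\le Cr_i^2$ edges in total. So one of these radii, say
$\rho_i$, has $|\partial B(v_i,\rho_i)|\le Cr_i$. The finite set
$S=\bigcup_iB(v_i,\rho_i)$ contains all trapped vertices and has
$|\partial S|\le Cx$. Hence $T\le a(S)\le M_a(Cx)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:YZ},
\[
|f(Y)-\E f(Y)|\le|f(Z)-\E f(Z)|+T+Cx .
\]
Proposition~\ref{prop:small} bounds the first term, and
Proposition~\ref{prop:A} or~\ref{prop:B} bounds the second. Thus the left side
is at most $Cx+CM_a(Cx)$ with probability at least $1-Ce^{-x}$. It remains to
recall that $x=\sqrt x\,\|\delta f\|_2$ and $a\le\delta f$.
\end{proof}

\begin{remark}
Let $X_v=K_v$ if $K_v$ is finite, and $X_v=\infty$ otherwise.
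Theorem~\ref{thm:main} also holds for bounded local functions of $X$, such as
the number of vertices of a finite set that lie in clusters of a given size. In
Definition~\ref{def:trunc}, take $Z_v=K_v$ if $v\in J$ and $|K_v|<R_v$, and
$Z_v=\infty$ otherwise. The proof is then unchanged.
\end{remark}

\subsection{Increasing observables have Gaussian upper tails}

Closing a cutset can only decrease $Y$. Accordingly, the second term of
Theorem~\ref{thm:main} is absent from the upper tail of an increasing function.

\begin{proposition}\label{prop:upper}
For every nonconstant increasing local $f$ and every $t>0$,
\[
\Pp\big(f(Y)-\E f(Y)\ge t\big)
\le\exp\Big(-\frac{t^2}{\kappa\chi\|\delta f\|_2^2}\Big).
\]
\end{proposition}

\begin{proof}
If $Y_v(\omega)=0$ and $Y_v(\omega')=1$, then $K_v(\omega)$ is finite and
$D(K_v(\omega))\ge1$. With $g(K)=\sum_{v\in K}\delta_vf$, monotonicity gives
\[
f(Y(\omega'))-f(Y(\omega))\le\sum_{K\in\cK(\omega)}g(K)D(K).
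\]
By the Cauchy--Schwarz inequality,
$\E\sum_{K\in\cK}|K|g(K)^2\le\chi\|\delta f\|_2^2$. So \eqref{eq:Pside} gives
$\E_\Q f(Y)-\E f(Y)\le(\kappa\chi H(\Q))^{1/2}\|\delta f\|_2$. If the event in
the statement has positive probability, take for $\Q$ the law $\Pp$ conditioned
on it.
\end{proof}

\subsection{Sharpness of the two terms}

We now specialize to $N_\Lambda$. The estimate is two-sided for each individual
set $\Lambda$, with constants that do not depend on $\Lambda$.

\begin{theorem}\label{thm:sharp}
There are $c,C>0$, depending only on $G$ and $p$, such that the following holds
for every finite $\Lambda\subset V$ with $n=|\Lambda|\ge1$. For all $t>0$,
\begin{equation}\label{eq:ub}
\Pp\big(|N_\Lambda-\theta n|\ge t\big)
\le C\exp\Big(-c\min\Big\{\frac{t^2}n,\ \Phi_\Lambda(ct)\Big\}\Big).
\end{equation}
For $\sqrt n\le t\le cn$,
\begin{equation}\label{eq:lb}
\Pp\big(N_\Lambda\le\theta n-t\big)
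\ge c\exp\Big(-C\min\Big\{\frac{t^2}n,\ \Phi_\Lambda(Ct)\Big\}\Big).
\end{equation}
\end{theorem}

\begin{proof}
Let $C_1\ge e$ be a constant for which Theorem~\ref{thm:main} holds, and take
\[
x=\min\Big\{\frac{t^2}{4C_1^2n},\ \frac1{2C_1}\Phi_\Lambda\Big(\frac t{2C_1}\Big)\Big\}.
\]
Then $C_1\sqrt{xn}\le t/2$. Also $C_1x<\Phi_\Lambda(t/2C_1)$, which means that
$C_1M_{\1_\Lambda}(C_1x)<t/2$. So the probability in \eqref{eq:ub} is at most
$C_1e^{-x}$, by Theorem~\ref{thm:main} if $x\ge1$ and trivially if $x<1$.

For \eqref{eq:lb}, call a vertex \emph{pendant} if it lies in an infinite
cluster and has exactly one open edge. This event has probability $b>0$: if an
infinite self-avoiding open path starts at $v$, one may close all the other
edges at $v$. By Proposition~\ref{prop:upper}, there is a constant $A$ such that
\begin{equation}\label{eq:A}
\Pp\big(N_{\Lambda'}>\theta|\Lambda'|+A\sqrt n\big)\le b/4
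\qquad\text{for all }\Lambda'\subset\Lambda .
\end{equation}
We produce the deficit in two ways.

\smallskip
\noindent\emph{Closing a cutset.} Let $t'=(1+A)t/\theta$, which is at most $n$
if $c$ is small. Choose a finite $S$ with $|S\cap\Lambda|\ge t'$ and
$|\partial S|=\Phi_\Lambda(t')$. The events
\[
\{\partial S\text{ is closed}\}
\quad\text{and}\quad
\{N_{\Lambda\setminus S}\le\theta|\Lambda\setminus S|+A\sqrt n\}
\]
are decreasing. By the Harris inequality and \eqref{eq:A}, both occur with
probability at least $\frac12(1-p)^{\Phi_\Lambda(t')}$. In that case
$N_\Lambda\le\theta(n-t')+A\sqrt n\le\theta n-t$.

\smallskip
\noindent\emph{Lowering the parameter.} Let $\varepsilon=4(1+A)t/(bn)$, which is
less than $1$ if $c$ is small. Obtain $\tilde\omega$ from $\omega$ by closing
each open edge of $\overline\Lambda$ independently with probability
$\varepsilon$. The number of pendant vertices of $\omega$ in $\Lambda$ is at
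most $n$ and has mean $bn$, so it is at least $bn/2$ with probability at least
$b/2$. By \eqref{eq:A}, with probability at least $b/4$ we have in addition
$N_\Lambda(\omega)\le\theta n+A\sqrt n$.

Fix such an $\omega$. Distinct pendant vertices have distinct open edges, so the
number of pendant vertices of $\Lambda$ that become isolated in $\tilde\omega$
is binomial, with mean $\mu\ge2(1+A)t\ge2$. A binomial variable is at least
$\lfloor\mu\rfloor\ge\mu/2$ with probability at least $1/2$. Hence the law
$\tilde\Pp$ of $\tilde\omega$ gives probability at least $b/8$ to the event
$\{N_\Lambda\le\theta n-t\}$. On the other hand,
\[
\E\Big[\Big(\frac{d\tilde\Pp}{d\Pp}\Big)^2\Big]
=\Big(1+\frac{\varepsilon^2p}{1-p}\Big)^{|\overline\Lambda|}\le e^{Ct^2/n}.
\]
The Cauchy--Schwarz inequality gives
$\Pp(N_\Lambda\le\theta n-t)\ge(b/8)^2e^{-Ct^2/n}$.

\smallskip
The larger of the two lower bounds gives \eqref{eq:lb}.
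\end{proof}

\section{Applications and examples}\label{sec:appl}

Each application below comes down to estimating the deterministic quantity
$\Phi_\Lambda$ or $M_a$.

\subsection{Surface-order large deviations on every transitive graph}

\begin{corollary}\label{cor:surface}
For every finite $\Lambda\subset V$ with $n=|\Lambda|\ge1$ and every $t>0$,
\begin{equation}\label{eq:universal}
\Pp\big(|N_\Lambda-\theta n|\ge t\big)
\le C\exp\big(-c\min\{t^2/n,\Phi(t)\}\big).
\end{equation}
For $\sqrt n\le t\le cn$, some set $\Lambda$ of size $n$ satisfies the reverse
inequality, with other constants. Moreover, for each $\varepsilon\in(0,\theta]$
there is $c_\varepsilon>0$ such that, for every nonempty finite $\Lambda$,
\begin{equation}\label{eq:macro}
(1-p)^{|\partial\Lambda|}
\le\Pp\big(N_\Lambda\le(\theta-\varepsilon)|\Lambda|\big)
\le C\exp\big(-c_\varepsilon\Phi(|\Lambda|)\big).
\end{equation}
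\end{corollary}

\begin{proof}
By \eqref{eq:subadd}, changing the argument of $\Phi$ by a constant factor
changes its value by at most a constant factor. So \eqref{eq:universal} follows
from \eqref{eq:ub} and $\Phi_\Lambda\ge\Phi$. For the reverse inequality, let
$C$ be the constant in \eqref{eq:lb}, and assume $Ct\le n$. Choose $\Lambda$ to
contain $\lceil Ct\rceil$ points of a set attaining $\Phi(Ct)$, so that
$\Phi_\Lambda(Ct)=\Phi(Ct)$. The upper bound in \eqref{eq:macro} is
\eqref{eq:universal} with $t=\varepsilon n$, since $\Phi(n)\le\Delta n$. The
lower bound comes from closing $\partial\Lambda$.
\end{proof}

Thus a macroscopic deficit has a cost of order $|\partial\Lambda|$ in every
large set whose boundary is within a constant factor of the isoperimetric
optimum.

\paragraph{Graphs of polynomial growth.}
Suppose that $|B(v,r)|$ is of order $r^d$ with $d\ge2$, and let $\Lambda$ be a
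ball with $n$ vertices. For $1\le t\le n$, the quantity $\Phi_\Lambda(t)$ is of
order $t^{(d-1)/d}$. The lower bound is in Theorem~\ref{thm:geom}. For the upper
bound, take a concentric ball of radius of order $t^{1/d}$, choosing the radius
as in the proof of Proposition~\ref{prop:B}. Hence, for $C\sqrt n\le t\le cn$,
\[
c\min\{t^2/n,\ t^{(d-1)/d}\}
\le-\log\Pp(N_\Lambda\le\theta n-t)
\le C\min\{t^2/n,\ t^{(d-1)/d}\}.
\]
The two regimes meet at $t=n^{d/(d+1)}$, the scale familiar from droplet
formation in the Ising model \cite{BCK}. On $\Z^d$ with $t$ proportional to $n$,
this is the classical surface order \cite{DS,Pis}.

\paragraph{The lamplighter group.}
Consider $(\Z/2\Z)\wr\Z$ with its standard generators. Its exponential growth
implies $\Phi(n)\ge cn/\log n$ for $n\ge2$ \cite{CSC}. Let $\Lambda$ consist of
the elements for which the lamplighter and all lit lamps lie in $\{1,\dots,k\}$.
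Then $n=k2^k$ and $|\partial\Lambda|\le C2^k$. By \eqref{eq:macro}, a
macroscopic deficit in $\Lambda$ has a cost of order $n/\log n$.

\subsection{Gaussian concentration and amenability}

For a nonempty $U\subset V$, define
\[
h(U)=\inf\{\cut(W)/|W|:\ W\subset U\text{ finite and nonempty}\}.
\]
Note that $h(V)=\inf|\partial S|/|S|$.

\begin{theorem}\label{thm:GCB}
For every $p\in(p_c,1)$, the field $(Y_v)_{v\in U}$ satisfies Gaussian
concentration if and only if $h(U)>0$. In particular, $Y$ satisfies Gaussian
concentration if and only if $G$ is nonamenable.
\end{theorem}

\begin{proof}
Suppose that $h=h(U)>0$ and that $f$ depends only on coordinates in $U$. A
finite set $S$ with $|\partial S|\le y$ has $|S\cap U|\le y/h$, so
$M_{\delta f}(y)\le\sqrt{y/h}\,\|\delta f\|_2$. Theorem~\ref{thm:main} gives a
constant $C'=C'(G,p,h)$ with
\[
\Pp\big(|f(Y)-\E f(Y)|>C'\sqrt x\,\|\delta f\|_2\big)\le Ce^{-x},
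\qquad x\ge1 .
\]
For a centered variable, such a tail bound implies the required bound on the
moment generating function \cite[Proposition~2.5.2]{Ver}.

Conversely, assume Gaussian concentration with constant $A$, and let
$W\subset U$ be finite and nonempty. Closing a minimal cutset, and applying the
Chernoff bound to $N_W$, we get
\[
(1-p)^{\cut(W)}\le\Pp(N_W=0)\le\exp\big(-\theta^2|W|/(2A)\big).
\]
Hence $h(U)>0$.
\end{proof}

\subsection{Traces on subgroups}

Even on an amenable graph, Gaussian concentration is restored by restriction to
a sufficiently thin set.

\begin{corollary}
Let $G$ be a Cayley graph of a finitely generated group $\Gamma$, let
$p\in(p_c,1)$, and let $U$ be a subgroup of $\Gamma$. Then $(Y_v)_{v\in U}$
satisfies Gaussian concentration if and only if $\Gamma$ is nonamenable or $U$
has infinite index.
\end{corollary}

\begin{proof}
We let $\Gamma$ act on $G$ by left multiplication. If $\Gamma$ is nonamenable,
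then $h(U)\ge h(V)>0$. If $U$ has infinite index, lift a geodesic ray of the
Schreier graph to a path $g_0=1,g_1,g_2,\dots$ in $G$ for which the cosets
$Ug_i$ are distinct. The infinite paths $(ug_i)_{i\ge0}$, $u\in U$, are
disjoint. Thus $\cut(W)\ge|W|$ for all finite $W\subset U$, and $h(U)\ge1$.

If $\Gamma$ is amenable and $U$ has finite index $k$, then every finite $S$ has
a translate $gS$ with $|gS\cap U|\ge|S|/k$. Since
$\cut(gS\cap U)\le|\partial S|$, we get $h(U)=0$. Theorem~\ref{thm:GCB} applies
in each case.
\end{proof}

For example, for $d\ge2$ and every $p\in(p_c,1)$, the trace of the infinite
cluster of $\Z^d$ on the hyperplane $\Z^{d-1}\times\{0\}$ satisfies Gaussian
concentration, although the infinite cluster itself does not.

\section{Open problems}\label{sec:open}

\subsection{The constant in the Gaussian regime}

Theorem~\ref{thm:sharp} determines the order of the exponent but not its leading
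constant. As long as a cutset is too expensive, one expects the variance to
determine that constant.

\begin{question}
Consider finite sets $\Lambda$ and numbers $t$ such that $t^2/|\Lambda|\to\infty$
and $t^2/|\Lambda|=o(\Phi(t))$. Is $-\log\Pp(N_\Lambda\le\theta|\Lambda|-t)$
asymptotic to $t^2/(2\operatorname{Var}N_\Lambda)$ on every transitive graph?
\end{question}

\subsection{The approach to the critical point}

Our constants depend on $p$ through Theorem~\ref{thm:DERST}, and we have not
tried to optimize them.

\begin{question}
On a nonamenable transitive graph, how does the best Gaussian concentration
constant of $Y$ behave as $p\downarrow p_c$?
\end{question}

\subsection{Dependent models}

Independence enters our proof both through Theorem~\ref{thm:DERST} and through
Marton's coupling.

\begin{question}
Does Theorem~\ref{thm:main} hold for the infinite clusters of the supercritical
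wired random-cluster model with $q>1$?
\end{question}

\end{document}
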